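\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\vec}[1]{\mathbf{#1}}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\title{Shock-Free Entropy Solutions and Nonuniqueness of Slow Shocks for Relativistic MHD Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that the second law of thermodynamics does not select a unique solution of the relativistic magnetohydrodynamic (RMHD) equations, even in one space dimension, for arbitrarily small data, and among solutions all of whose jumps are classical. Near each state of an explicit open dense set, every Riemann problem whose Lax solution contains a slow shock has infinitely many entropy solutions in which the slow shocks are replaced by \emph{continuous, exactly isentropic} waves. These solutions have strong traces, and their remaining jumps are Lax admissible. For an open set of isentropic jumps, with arbitrary smooth isentropic data on either side, there are infinitely many local solutions with no discontinuity at positive times. Hence the uniqueness theory for extremal shocks among solutions with strong traces does not extend to the intermediate shocks of RMHD. The main ingredients are (i) a nondegeneracy property of the RMHD wave speeds, (ii) a Nash iteration that preserves two identities due to Lorentz invariance, and (iii) a new wave curve along which a compression is supported by Alfv\'en waves.
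\end{abstract}

\section{Introduction}

Relativistic magnetohydrodynamics (RMHD) is the standard model of a perfectly conducting fluid moving at speeds comparable to that of light. For flows depending on $t$ and one space variable $x$, the condition $\nabla\cdot\vec B=0$ makes $B_1$ a constant. With the speed of light equal to one, the remaining equations are
\begin{equation}\label{rmhd}
\partial_t\vec U+\partial_x\vec F(\vec U)=\vec 0,\qquad \vec U=(D,\vec m,B_2,B_3,E),
\end{equation}
\[
\vec F=\big(Dv_1,\ v_1\vec m-B_1\gamma^{-1}\vec b+p_{tot}\vec 1_1,\ v_1B_2-B_1v_2,\ v_1B_3-B_1v_3,\ m_1\big).
\]
Here $\rho>0$ is the rest-mass density, $p>0$ the pressure, $\vec v$ the velocity, $\gamma=(1-|\vec v|^2)^{-1/2}$, and $\vec 1_j$ is the $j$th unit vector. Moreover,
\begin{gather*}
D=\rho\gamma,\qquad \vec m=(\rho h\gamma^2+|\vec B|^2)\vec v-(\vec v\cdot\vec B)\vec B,\qquad E=\rho h\gamma^2-p_{tot}+|\vec B|^2,\\
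\vec b=\gamma^{-1}\vec B+\gamma(\vec v\cdot\vec B)\vec v,\qquad p_{tot}=p+\tfrac12\big(\gamma^{-2}|\vec B|^2+(\vec v\cdot\vec B)^2\big).
\end{gather*}
The gas is ideal, so that $h=1+\Gamma p/((\Gamma-1)\rho)$ with $1<\Gamma\le2$. In terms of $S=\ln(p\rho^{-\Gamma})$, the second law requires
\begin{equation}\label{second}
\partial_t\big(Df(S)\big)+\partial_x\big(Dv_1f(S)\big)\ge0\qquad\text{for all smooth nondecreasing }f.
\end{equation}

Wu and Shu \cite{WS} constructed semi-discrete RMHD schemes of arbitrary order that satisfy a discrete form of \eqref{second} with $f(S)=S$. For non-relativistic MHD, later schemes combine entropy stability with conservation and an exact divergence constraint \cite{LGJZ}, or enforce several entropy inequalities at the fully discrete level \cite{CWY}. The aim of such designs is that limits of numerical solutions be entropy solutions. This identifies the limit only if entropy solutions are unique.

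Uniqueness holds in the class of solutions with small total variation \cite{BD,BG}; see \cite{Br} for a survey. Entropy stability provides no such bound. Beyond that class, the main tool is the relative entropy method of DiPerna \cite{Di}. Leger and Vasseur \cite{LV} used it to prove, for a wide class of systems, that shocks of the two \emph{extremal} families are unique among bounded entropy solutions with strong one-sided traces on Lipschitz curves. Chen, Krupa and Vasseur \cite{CKV} extended this to small BV solutions of $2\times2$ systems. Magnetized fluids also have shocks of \emph{intermediate} families, namely the slow shocks. Kang and Vasseur \cite{KV} showed that the weighted contraction behind this theory fails for intermediate shocks of isentropic MHD. That failure does not decide whether such shocks are unique.

This paper proves that weak slow shocks of RMHD are not unique in this class. The results hold near any \emph{generic} state. Such states are defined by explicit algebraic conditions (Definition \ref{generic}) and form an open dense set. The findings are the following.
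\begin{enumerate}
\item Every small Riemann problem whose Lax solution contains a slow shock has infinitely many entropy solutions with no slow shock (Theorem \ref{main}). They are continuous outside at most five rays, each of which carries a classical admissible jump. The same nonuniqueness arises from Lipschitz initial data (Corollary \ref{lip}).
\item For an open set of isentropic jumps, with arbitrary smooth isentropic data on both sides, there are infinitely many local solutions that are continuous for $t>0$ and satisfy \eqref{second} with equality (Theorem \ref{smooth}). No admissibility test applied at discontinuities can exclude them.
\item Both results follow from a general principle (Theorem \ref{nash}). A solution of a relaxed system, whose unresolved energy is small and lies mostly in the two Alfv\'en families, is a weak limit of continuous isentropic solutions.
\end{enumerate}

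Two works are closest to this one. Chen, Vasseur and Yu \cite{CVY} obtained nonunique continuous weak solutions of certain $2\times2$ systems. They impose no entropy inequality, their initial data are produced by the construction, and they ask whether a convex entropy could restore uniqueness. From them we take the ideas of expanding the error in the quadratic self-interactions of the wave families and of adding a second harmonic. Krupa \cite{Kr} carried out one-dimensional convex integration with a strictly convex entropy. He obtained nonunique Riemann solutions of isentropic gas dynamics, for a specially constructed pressure law, in connection with the failure of strong traces. Here the equations are the physical ones, the shock is arbitrarily weak, and strong traces exist. Our result also differs from the examples of multiple self-similar solutions in \cite{Se,To}, since in our setting the small classical self-similar solution is unique.

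The iteration follows the pattern of Nash \cite{Na}. The formulation as a differential inclusion goes back to \cite{KMS}, and convex integration under a constraint on minors to \cite{MS}. Fan-shaped relaxed solutions, and the passage to Lipschitz data through a compression wave, were used in two space dimensions in \cite{CDK}.

The paper is organized as follows. Section \ref{s2} analyzes the entropy and the wave speeds. Section \ref{s3} introduces the relaxed system and derives the oscillations used in the iteration of Section \ref{s4}. Riemann problems are treated in Section \ref{s5} and piecewise smooth data in Section \ref{s6}. Section \ref{s7} concludes.

\section{Entropy and Characteristic Analysis}\label{s2}

\begin{definition}
An \emph{entropy solution} is a weak solution of \eqref{rmhd} that takes values in a compact set of physical states, attains its initial data in $L^1_{loc}$, and satisfies \eqref{second} in the sense of distributions. A weak solution is \emph{isentropic} if $S$ is constant.
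\end{definition}

By conservation of mass, isentropic solutions satisfy \eqref{second} with equality. We only consider $B_1\neq0$. Since $\vec B\mapsto-\vec B$ is a symmetry, we assume $B_1>0$.

\subsection{The Mass Coordinate}

We recall from \cite{RS,WS} that $\mathcal E=-DS/(\Gamma-1)$ has positive definite Hessian as a function of $\vec U$. The formula for its gradient in \cite[Section 2]{WS} is equivalent to
\begin{equation}\label{gibbs}
dE=\vec v\cdot d\vec m+\gamma^{-1}(b_2\,dB_2+b_3\,dB_3+h\,dD)+\frac{p}{\Gamma-1}\,dS .
\end{equation}
Define
\[
\vec n=\frac1D\Big(1,\frac{B_2}{B_1},\frac{B_3}{B_1},\vec m\Big)\in\R^6,\qquad \bm\sigma=B_1\gamma^{-1}\vec b-p_{tot}\vec 1_1,\qquad J=\begin{pmatrix}0&I_3\\ I_3&0\end{pmatrix}.
\]

\begin{lemma}\label{mass}
Fix $S$. Then $\vec n$ is a local coordinate on the isentrope, and $\Phi(\vec n):=E/D$ satisfies $\Phi''>0$ and $\Phi'=(\bm\sigma,\vec v)$. Suppose that $\psi=(\vec X,\vec P,\Theta):[0,T)\times\R\to\R^3\times\R^3\times\R$ is Lipschitz and satisfies
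\begin{equation}\label{incl}
\partial_s\psi=(\vec n,\Phi),\qquad \partial_t\psi=\big(J\Phi',\tfrac12\Phi'\cdot J\Phi'\big)=(\vec v,\bm\sigma,\vec v\cdot\bm\sigma)
\end{equation}
almost everywhere, for states in a compact part of the isentrope. Then $(t,s)\mapsto(t,x)=(t,X_1)$ is bi-Lipschitz, and these states form an isentropic weak solution of \eqref{rmhd}.
\end{lemma}

\begin{proof}
The function $\mathcal E/D$ of $(\vec n,E/D)$ is a perspective transform of $\mathcal E$, so its Hessian is positive definite. By \eqref{gibbs}, $S$ increases with $E/D$. Hence the level sets of $S$ are graphs with $\Phi''>0$. The formula for $\Phi'$ follows from \eqref{gibbs} and the identity $\vec v\cdot\vec m+\gamma^{-1}\vec b\cdot\vec B+\rho h=E+p_{tot}$.

The rest is the usual change of variables (cf.\ \cite{Wa}). It is bi-Lipschitz because $\partial_sX_1=1/D$, and $ds=D\,dx-Dv_1dt$. Since $\vec v\cdot\bm\sigma=v_1E-m_1$, we obtain
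\begin{equation}\label{pot}
d(s,\vec P,B_1X_2,B_1X_3,\Theta)=\vec U\,dx-\vec F(\vec U)\,dt .
\end{equation}
Thus the form on the right is closed, which is \eqref{rmhd}.
\end{proof}

Conversely, an isentropic solution determines $s$ and $\psi$ through \eqref{pot}. We normalize both to vanish at the origin.

\subsection{Wave Speeds and Generic States}

We use the Minkowski product of signature $(-,+,+,+)$ and the four-vectors $u=(\gamma,\gamma\vec v)$ and $b=(\gamma\,\vec v\cdot\vec B,\vec b)$. They satisfy $u\cdot u=-1$, $u\cdot b=0$ and $|b|^2:=b\cdot b=2(p_{tot}-p)$. Put $\vec u_\perp=\gamma(v_2,v_3)$, $\vec b_\perp=(b_2,b_3)$ and
\[
w=\rho h,\qquad H=w+|b|^2,\qquad c^2=\frac{\Gamma p}{w},\qquad \kappa=\frac1{c^2}-1=\frac{\rho}{\Gamma p}+\frac{2-\Gamma}{\Gamma-1},\qquad \gamma_\perp^2=1+|\vec u_\perp|^2 .
\]
Along an isentrope, $w$ and $c$ increase with $\rho$, while $\kappa>0$ decreases. Direct calculation gives
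\begin{equation}\label{perp}
\vec u_\perp\cdot\vec b_\perp=\gamma_\perp^2\,\vec v\cdot\vec B-v_1B_1,\qquad |b|^2=|\vec b_\perp|^2+\gamma_\perp^{-2}\big(B_1^2-(\vec u_\perp\cdot\vec b_\perp)^2\big).
\end{equation}

For $k=(\lambda,1,0,0)$ let $a=u\cdot k$, $\cB=b\cdot k$ and $G=k\cdot k$. The eigenvalues of $\vec F'(\vec U)$ are the roots $\lambda$ of
\[
a\,(Ha^2-\cB^2)\,\mathcal D=0,\qquad \mathcal D:=\kappa wa^4-(H+\kappa|b|^2)a^2G+\cB^2G;
\]
see \cite{An,Anton}. The three factors give the contact, Alfv\'en and magnetosonic speeds. The contact field is linearly degenerate. The speed in the mass coordinate is $\mu=D(\lambda-v_1)$. For $\mu\ne0$ we use the variable
\begin{equation}\label{Y}
Y=-\frac{\cB}{a\sqrt H}=\frac1{\sqrt H}\Big(\frac{\rho B_1}{\gamma\mu}-\vec v\cdot\vec B\Big),
\end{equation}
which is an increasing affine function of $1/\mu$. The Alfv\'en speeds correspond to $Y=\pm1$. Set
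\[
Y_0=-\frac{\vec u_\perp\cdot\vec b_\perp}{\gamma_\perp^2\sqrt H},\qquad \alpha_1=\frac{\kappa|b|^2}{H},\qquad \alpha_2=\frac{B_1^2}{\gamma_\perp^4H},\qquad \alpha_3=\frac{\kappa wB_1^2}{\gamma_\perp^2H^2}.
\]
From $a=-\mu/\rho$, $\gamma_\perp^2=\gamma^2(1-v_1^2)$ and \eqref{perp}, we find
\begin{gather}
\frac G{a^2}=\Big(\frac{\gamma_\perp\rho}{\gamma\mu}-\frac{v_1}{\gamma_\perp}\Big)^2-\frac1{\gamma_\perp^2}=\frac{\gamma_\perp^2H}{B_1^2}\big((Y-Y_0)^2-\alpha_2\big),\label{G}\\
\frac{\mathcal D}{a^4}=\frac{\gamma_\perp^2H^2}{B_1^2}\,\cP(Y),\qquad \cP(Y):=(Y^2-1-\alpha_1)\big((Y-Y_0)^2-\alpha_2\big)+\alpha_3.\label{P}
\end{gather}

\begin{lemma}\label{speeds}
Suppose that
\begin{equation}\label{G1}
B_1\ne0,\qquad \det(\vec u_\perp,\vec b_\perp)\ne0,\qquad \vec u_\perp\cdot\vec b_\perp\ne0 .
\end{equation}
Then \eqref{rmhd} is strictly hyperbolic. Its six non-contact speeds and their values of $Y$ satisfy
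\[
\mu_1<\mu_2<\mu_3<0<\mu_4<\mu_5<\mu_6,\qquad Y_3<Y_2=-1<Y_1<Y_6<Y_5=1<Y_4 .
\]
Moreover, $dY_1,dY_3,dY_4,dY_6$ are linearly independent on the isentrope.
\end{lemma}

\begin{proof}
The Cauchy--Schwarz inequality in the orthogonal complement of $u$, applied to $b$ and $k+au$, gives
\begin{equation}\label{CS}
\cB^2<|b|^2(G+a^2).
\end{equation}
It is strict because $\vec u_\perp$ and $\vec b_\perp$ are independent. Let $I$ be the interval of $Y$ on which \eqref{G} is nonpositive. It contains the value with $1/\mu=0$, where \eqref{G} equals $-\gamma^{-2}$. By \eqref{CS}, $Y^2\le|b|^2/H<1$ on $I$, so $\cP\ge\alpha_3>0$ there. At $Y=\pm1$, \eqref{CS} gives $\mathcal D/a^4=\kappa(w-|b|^2G/a^2)<0$. Therefore $\cP$ has one root below $-1$, one between $-1$ and $I$, one between $I$ and $1$, and one above $1$. This proves the ordering.

The roots are simple, so it remains to show that the four lower coefficients of $\cP$ have independent differentials. The coefficients of $Y^3$, $Y$, $Y^2$ and $1$ are
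\[
-2Y_0,\qquad 2Y_0(1+\alpha_1),\qquad Y_0^2-\alpha_2-1-\alpha_1,\qquad \alpha_3-(1+\alpha_1)(Y_0^2-\alpha_2).
\]
Since $Y_0\ne0$, it suffices to treat $Y_0$, $\alpha_1$, $\alpha_2$ and $\alpha_3^2/\alpha_2=\kappa^2w^2B_1^2/H^3$.

The variables $(w,v_1,\vec u_\perp,\vec b_\perp)$ are coordinates on the isentrope. By \eqref{G1} and \eqref{perp}, the functions $w,|b|^2,\gamma_\perp,Y_0$ have independent differentials. Now $\alpha_1$ and $\alpha_3^2/\alpha_2$ depend only on $(w,|b|^2)$, and $\partial\alpha_2/\partial\gamma_\perp\neq0$. With $y=|b|^2/H\in(0,1)$ and $\kappa_1=d\ln\kappa/d\ln w<0$,
\[
\det\frac{\partial(\ln\alpha_1,\ln(\alpha_3^2/\alpha_2))}{\partial(\ln|b|^2,\ln w)}
=\det\begin{pmatrix}1-y&\kappa_1-(1-y)\\-3y&2+2\kappa_1-3(1-y)\end{pmatrix}=(2+y)\kappa_1-(1-y)<0 .\qedhere
\]
\end{proof}

The families $1,6$ are \emph{fast}, $2,5$ are \emph{Alfv\'en}, and $3,4$ are \emph{slow}.

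\begin{definition}\label{generic}
A state is \emph{generic} if it satisfies \eqref{G1} and
\begin{equation}\label{G2}
Y_j\Big(Y_j^2-1+\frac{\kappa w}{2H}\Big)\ne0\qquad\text{for }j=1,6 .
\end{equation}
\end{definition}

Generic states form an open dense set of full measure. Indeed, \eqref{G1} fails on a proper analytic subset. At a fast root, $\partial\cP/\partial Y_0=-2(Y^2-1-\alpha_1)(Y-Y_0)\neq0$. Hence $Y_1$ and $Y_6$ have nonzero derivative in $Y_0$ at fixed $w,|b|^2,\gamma_\perp$, and \eqref{G2} fails only on hypersurfaces.

\subsection{Variation of the Wave Speeds}

Choose eigenvectors with $J\Phi''\vec r_j=-\mu_j\vec r_j$ and $\Phi''(\vec r_j,\vec r_j)=1$. Then
\begin{equation}\label{eig}
(\Phi''+\mu_jJ)\vec r_j=0,\qquad \vec r_j\cdot J\vec r_j=-1/\mu_j,\qquad \Phi'''(\vec r_j,\vec r_j,\cdot)=\nabla_{\vec n}\ln|\mu_j|=:\vec g_j .
\end{equation}
The last identity follows by differentiating the first and multiplying by $\vec r_j$. For the magnetosonic families define
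\[
T_j=\frac{\vec g_5\cdot\vec r_j}{\mu_5-\mu_j}-\frac{\vec g_2\cdot\vec r_j}{\mu_2-\mu_j},\qquad j=1,3,4,6 .
\]

\begin{lemma}\label{signs}
At a generic state the Alfv\'en fields are linearly degenerate. The magnetosonic fields are genuinely nonlinear and satisfy $T_j\ne0$. For the slow fields, $\vec r_j$ can be oriented so that both $\vec g_j\cdot\vec r_j>0$ and $T_j>0$.
\end{lemma}

\begin{proof}
Freeze $\lambda$ at the speed of family $j$ and rescale $k$ so that $G=1$. Let a dot denote differentiation along $\vec r_j$. The eigenvector equation $\dot{\vec F}=\lambda\dot{\vec U}$ says that
\[
\rho a,\qquad V=ab-\cB u,\qquad W=Hau+p_{tot}k-\cB b
\]
are stationary. (The first two components of $V$ are constant multiples of $B_1$.) In particular, freezing $\lambda$ and freezing $\mu$ are equivalent to first order. The scalars
\[
V\cdot W=wa\cB,\qquad V\cdot V=a^2|b|^2-\cB^2,\qquad W\cdot k-V\cdot V=wa^2+p+\tfrac12|b|^2
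\]
are then stationary as well (cf.\ \cite{Li}). Put $\iota=\dot\rho/\rho$, so that $\dot a=-a\iota$, $\dot p=wc^2\iota$ and $\dot w=w(1+c^2)\iota$. The three scalars give, in turn,
\begin{equation}\label{dots}
\dot\cB=-c^2\cB\iota,\qquad (|b|^2)^{\textstyle\cdot}=2(|b|^2-c^2HY^2)\iota,\qquad \varphi\,\iota=0,
\end{equation}
where
\[
\varphi:=|b|^2+wc^2-c^2HY^2-w(1-c^2)a^2=-c^2\mathcal D/a^2 .
\]

For an Alfv\'en field $\varphi\ne0$. Hence $\iota=0$ and $\dot Y=0$, so the speed is stationary. This is linear degeneracy.

For a magnetosonic field $\iota\ne0$. Otherwise $\dot V=\dot W=0$ would read $a\dot b=\cB\dot u$ and $Ha\dot u=\cB\dot b$, which force $\dot u=\dot b=0$. Orient $\vec r_j$ so that $\iota>0$. As only signs matter, take $\iota=1$. Then \eqref{dots} gives
\[
\dot Y=c^2Y\Big(Y^2-1+\frac{\kappa w}{2H}\Big).
\]
By \eqref{Y}, $(Y-1)/(Y+1)=(\mu^{-1}-\mu_5^{-1})/(\mu^{-1}-\mu_2^{-1})$. Its logarithmic derivative at frozen $\mu=\mu_j$ is
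\[
\frac{2\dot Y}{Y^2-1}=\mu_jT_j .
\]
Thus $T_1,T_6\ne0$ by \eqref{G2}. For the slow fields, $Y^2>1$ and $Y$ has the sign of $\mu_j$, so $T_j>0$.

Finally, set $\Xi_1=(1-c^2)a^2-c^2$ and $\Xi_2=w(1+a^2)-HY^2$. The relation $\varphi=0$ reads $|b|^2=c^2HY^2+w\Xi_1$. It implies
\[
(1-c^2)\Xi_2=H(1-Y^2),\qquad \Xi_1\Xi_2=|b|^2(1+a^2)-\cB^2>0,
\]
where the inequality is \eqref{CS}. So $\Xi_1$ and $\Xi_2$ have the sign of $1-Y^2$. Using \eqref{dots} and $(HY^2)^{\textstyle\cdot}=2(1-c^2)HY^2$, we obtain
\[
\dot\varphi=(1-c^2)(3w\Xi_1+2c^2\Xi_2)+(c^2)^{\textstyle\cdot}\,\Xi_2,
\]
which has the same sign. Hence, at frozen speed, the derivative of $\cP(Y)$ along $\vec r_j$ has the sign of $Y^2-1$. It is nonzero, which is genuine nonlinearity. For $j=3,4$ it is positive, while $\cP'(Y_3)<0<\cP'(Y_4)$. Therefore $|1/\mu_j|$ decreases along $\vec r_j$, that is, $\vec g_j\cdot\vec r_j>0$.
\end{proof}

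\begin{lemma}\label{indep}
At a generic state the six vectors $\vec q_j=(\vec g_j,1,-\mu_j)\in\R^8$ are linearly independent.
\end{lemma}

\begin{proof}
Put $\zeta_j=1/\mu_j$ and suppose $\sum_jy_j\zeta_j\vec q_j=0$. Then $\sum y_j\,d\zeta_j=0$, $\sum y_j\zeta_j=0$ and $\sum y_j=0$. By \eqref{Y}, $Y_j$ is an affine function of $\zeta_j$ whose coefficients do not depend on $j$. Hence $\sum y_j\,dY_j=0$. Since $Y_2$ and $Y_5$ are constant, Lemma \ref{speeds} gives $y_1=y_3=y_4=y_6=0$. Then $y_2=y_5=0$ because $\zeta_2\ne\zeta_5$.
\end{proof}

The entries of $\vec q_j$ are the mean stress, the energy and minus the energy flux of a weak $j$-wave of unit energy, as in the classical theory of wave action \cite{De}.

\section{The Relaxed System and Derivation of the Oscillations}\label{s3}

From now on $\vec U_*$ is a fixed generic state, with coordinates $(\vec n_*,S_*)$. We work on one isentrope with $S$ near $S_*$. All auxiliary functions of the state depend smoothly on $S$, and all constants are uniform in $S$.

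\subsection{The Relaxed System}

Write a possible value of $\nabla\psi=(\partial_s\psi,\partial_t\psi)$ as $Z=((\vec n,\hat E),(J\vec z,Q))\in\R^7\times\R^7$. Its \emph{defect} is
\[
\Delta(Z)=\big(\vec z-\Phi'(\vec n),\ \hat E-\Phi(\vec n),\ Q-\tfrac12\vec z\cdot J\vec z\big)\in\R^8 .
\]
The pair $(\vec n,\Delta)$ is a coordinate system, and \eqref{incl} means that $\nabla\psi\in\cK:=\{\Delta=0\}$. Let $Z_*$ correspond to $\vec U_*$. For $\vec a\in\R^7$ put $[\vec a]_\mu=(\vec a,-\mu\vec a)$, the gradient of $(s-\mu t)\vec a$.

\begin{lemma}\label{expand}
For each $j$ there are smooth $\vec a_j(\vec n),\vec d_j(\vec n)\in\R^7$ and $\beta_{j2}(\vec n),\beta_{j5}(\vec n)\in\R$ such that, for $Z_0\in\cK$ near $Z_*$,
\[
\Delta\big(Z_0+[y\vec a_j+y'\vec d_j]_{\mu_j}\big)=-\tfrac12y^2\vec q_j+y'(\vec q_j+\beta_{j2}\vec q_2+\beta_{j5}\vec q_5)+O(|y|^3+|yy'|+|y'|^2).
\]
All coefficients are evaluated at $Z_0$, and $\beta_{j2}=\beta_{j5}=0$ for $j=2,5$.
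\end{lemma}

\begin{proof}
Take $\vec a_j=(\vec r_j,\Phi'\cdot\vec r_j)$ and $\vec d_j=(\vec c,\Phi'\cdot\vec c+c_0)$, with $\vec c$ and $c_0$ to be chosen. The increment of $\vec z$ is $-\mu_jJ$ times that of $\vec n$. By Taylor's formula and \eqref{eig}, the defect equals
\[
-\tfrac12y^2\vec q_j+y'\big(-(\Phi''+\mu_jJ)\vec c,\ c_0,\ -\mu_jc_0\big)
\]
up to the stated error. The range of the symmetric matrix $\Phi''+\mu_jJ$ is $\vec r_j^\perp$. So we can take $c_0=1+\beta_{j2}+\beta_{j5}$ and solve smoothly for $\vec c$, provided that
\[
(\vec g_j+\beta_{j2}\vec g_2+\beta_{j5}\vec g_5)\cdot\vec r_j=0,\qquad \beta_{j2}(\mu_2-\mu_j)+\beta_{j5}(\mu_5-\mu_j)=0 .
\]
For $j=2,5$, zero is a solution by linear degeneracy. For the other $j$ this system is uniquely solvable because $T_j\ne0$.
\end{proof}

Invariance under boosts along the $x$-axis, and under rotations about it, yields two identities. To state them, associate with $\psi$ the two pairs of $\R^2$-valued maps
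\begin{equation}\label{pairs}
(\vec A,\vec C)=\big((t,X_1),(-P_1,\Theta)\big)\qquad\text{and}\qquad(\vec A,\vec C)=\big((X_2,X_3),(P_3,-P_2)\big).
\end{equation}
For each pair, $dA_1\wedge dC_1+dA_2\wedge dC_2$ is a function of $\nabla\psi$ times $dt\wedge ds$. Call these functions $\cN_1$ and $\cN_2$, and let $\cN=(\cN_1,\cN_2)$. On $\cK$,
\[
D\cN_1=-m_1+v_1E-\vec v\cdot\bm\sigma=0,\qquad D\cN_2=v_2m_3-v_3m_2-\gamma^{-1}(B_2b_3-B_3b_2)=0 .
\]
The \emph{relaxed system} is
\[
\nabla\psi\in\cM:=\{\cN=0\}.
\]

On $\cK$, the Jacobian determinants of the two maps $\vec A$ are $1/D$ and $\det(\vec u_\perp,\vec b_\perp)/(B_1D)$. Hence both matrices $\nabla\vec A$ are invertible near $Z_*$. Moreover,
\[
\cN(Z+[\vec a]_\mu)=\cN(Z)+L(Z,\mu)\vec a,
\]
where $L(Z,\mu):\R^7\to\R^2$ is linear. If $\vec a_A$ and $\vec a_C$ denote the parts of $\vec a$ belonging to a pair \eqref{pairs}, with zero entry for $t$, the corresponding component of $L\vec a$ is the coefficient of
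\begin{equation}\label{L}
(\vec a_C\cdot d\vec A-\vec a_A\cdot d\vec C)\wedge(ds-\mu\,dt).
\end{equation}
The two pairs involve disjoint components of $\psi$. It follows that $L$ is onto near $Z_*$.

\begin{lemma}\label{chart}
For $Z_0\in\cK$ near $Z_*$ one has $\vec a_j,\vec d_j\in\ker L(Z_0,\mu_j)$. Let $\Lambda(\vec n):\R^8\to\R^6$ be a smooth family of linear maps with $\Lambda\vec q_j=\vec 1_j$, and put $\vec e(Z)=\Lambda(\vec n)\Delta(Z)$. Then $(\vec n,\vec e)$ is a chart of $\cM$ near $Z_*$. In this chart $\cK=\{\vec e=0\}$ and $\Delta=\sum_je_j\vec q_j+O(|\vec e|^2)$.
\end{lemma}

\begin{proof}
Since $\cN$ vanishes on $\cK$, we have $\cN=\Lambda_0(\vec n)\Delta+O(|\Delta|^2)$. The matrix $\Lambda_0$ has rank two because $L$ is onto. On the line $Z_0+y[\vec a_j]_{\mu_j}$, the function $\cN$ is affine and is $O(y^2)$ by Lemma \ref{expand}. So it vanishes identically, which gives $L\vec a_j=0$ and $\Lambda_0\vec q_j=0$. Then $\cN=O(|y'|^2)$ on the line $Z_0+y'[\vec d_j]_{\mu_j}$, so $L\vec d_j=0$.

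By Lemma \ref{indep}, $\Lambda$ exists and the $\vec q_j$ form a basis of $\ker\Lambda_0$. Thus $(\Lambda,\Lambda_0)$ is invertible, and $(\vec n,\vec e,\cN)$ is a local coordinate system on $\R^{14}$. The remaining claims follow.
\end{proof}

One may regard $e_j$ as the energy of unresolved $j$-waves. Lemma \ref{chart} shows that \emph{every} small error can be absorbed in these six energies, as long as the relaxed system holds exactly.

\subsection{Oscillations That Preserve the Relaxed System}

\begin{lemma}\label{osc}
Let $\Omega\subset\R^2$ be open, and let $\psi$ and $\mu$ be smooth on $\Omega$, with $\nabla\psi\in\cM$ close to $Z_*$. Let $\vec a,\vec d\in C_c^\infty(\Omega;\R^7)$ be small, with values in $\ker L(\nabla\psi,\mu)$. Then there is a smooth phase $\theta$ such that, for all large $N$, there is a smooth $\tilde\psi$ with $\nabla\tilde\psi\in\cM$ and
\[
\tilde\psi=\psi+O(N^{-1}),\qquad \nabla\tilde\psi=\nabla\psi+[\vec a\cos N\theta+\vec d\cos2N\theta]_\mu+O(N^{-1}).
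\]
It equals $\psi$ outside the supports of $\vec a$ and $\vec d$. Smallness is required only in the supremum norm.
\end{lemma}

\begin{proof}
Cut off $\mu$ outside a neighborhood of the supports, and solve $\theta_t+\mu\theta_s=0$ with $\theta(0,s)=s$. Then $\theta_s>0$ and $d\theta=\theta_s(ds-\mu\,dt)$. Put
\[
\vec f(t,s,\vartheta)=\theta_s^{-1}\big(\vec a\sin\vartheta+\tfrac12\vec d\sin2\vartheta\big).
\]
We treat the two pairs \eqref{pairs} separately. By \eqref{L},
\[
\vec f_C\cdot d\vec A-\vec f_A\cdot d\vec C=l\,d\theta
\]
for a smooth function $l(t,s,\vartheta)$ that is odd and periodic in $\vartheta$. The function $l+\vec f_C\cdot\partial_\vartheta\vec f_A$ is also odd and periodic. Hence its primitive $g$ in $\vartheta$, with $g(t,s,0)=0$, is periodic.

Evaluate everything at $\vartheta=N\theta$ and set $\tilde{\vec A}=\vec A+N^{-1}\vec f_A$. The matrix $\nabla\tilde{\vec A}$ is invertible for large $N$, since $\vec a$ and $\vec d$ are small. We may therefore define $\tilde{\vec C}$ by
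\[
\tilde{\vec C}\cdot d\tilde{\vec A}=\vec C\cdot d\vec A+d\big(N^{-1}\vec C\cdot\vec f_A+N^{-2}g\big).
\]
The right side is closed, so the new pair satisfies its constraint exactly. Let $d'$ denote differentiation at fixed $\vartheta$. By the choice of $g$, the right side equals
\[
(\vec C+N^{-1}\vec f_C)\cdot d\tilde{\vec A}+N^{-2}(d'g-\vec f_C\cdot d'\vec f_A).
\]
Thus $\tilde{\vec C}-\vec C-N^{-1}\vec f_C$ is $N^{-2}$ times a smooth function of $(t,s,N\theta,N^{-1})$. This function is periodic in $N\theta$ and vanishes outside the supports. The difference is therefore $O(N^{-1})$ in $C^1$, which proves the lemma.
\end{proof}

\section{Construction of Continuous Isentropic Solutions}\label{s4}

In this section $|\cdot|$ is the maximum norm, $\delta$ is a smooth positive \emph{function} on an open set $\Omega$, and all estimates are pointwise.

\begin{lemma}\label{step}
Fix $C_0$ and a family $j$. Let $\psi$ be smooth, with $\nabla\psi\in\cM$ close to $Z_*$ and $|\vec e(\nabla\psi)|\le C_0\delta^2$. Let $\varrho\in C_c^\infty(\Omega)$ satisfy $|\varrho|\le C_0\delta$. If $\sup\delta$ is small, there is a smooth $\tilde\psi$ with $\nabla\tilde\psi\in\cM$ and
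\[
\nabla\tilde\psi=\nabla\psi+O(\delta),\qquad 
\vec e(\nabla\tilde\psi)=\vec e(\nabla\psi)-\varrho^2\vec 1_j+\varrho^2\cos(2N\theta)(\beta_{j2}\vec 1_2+\beta_{j5}\vec 1_5)+O(\delta^3).
\]
It equals $\psi$ outside $\operatorname{supp}\varrho$ and is uniformly as close to $\psi$ as desired. The implied constants and the required smallness depend only on $C_0$ and $\vec U_*$.
\end{lemma}

\begin{proof}
Write $Z=\nabla\psi$, and let $Z_0\in\cK$ have the same $\vec n$. Then $Z-Z_0=O(\delta^2)$. Let $\Pi$ be the orthogonal projection onto $\ker L(Z,\mu_j(\vec n))$, which depends smoothly on $Z$. Apply Lemma \ref{osc} with
\[
\mu=\mu_j(\vec n),\qquad \vec a=2\varrho\,\Pi\vec a_j(\vec n),\qquad \vec d=\varrho^2\,\Pi\vec d_j(\vec n).
\]
By Lemma \ref{chart}, $\Pi$ changes $\vec a_j$ and $\vec d_j$ by $O(\delta^2)$. Take $N$ so large that the errors in Lemma \ref{osc} are below the minimum of $\delta^3$ on $\operatorname{supp}\varrho$. Then
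\[
\nabla\tilde\psi=Z+Z_1+O(\delta^3),\qquad Z_1=[2\varrho\cos(N\theta)\,\vec a_j+\varrho^2\cos(2N\theta)\,\vec d_j]_{\mu_j}=O(\delta).
\]
Since $\Delta(Z_0)=0$, we have $\Delta(Z+Z_1)=\Delta(Z)+\Delta(Z_0+Z_1)+O(\delta^3)$. Now use Lemma \ref{expand} and $2\cos^2\vartheta=1+\cos2\vartheta$. Finally, $\Lambda$ changes by $O(\delta)$, which contributes another $O(\delta^3)$.
\end{proof}

Removing magnetosonic energy therefore disturbs the Alfv\'en energies, whereas removing Alfv\'en energy disturbs nothing at leading order. This triangular structure is what gives uniform convergence of the gradients.

Let $\bar\beta$ bound all $|\beta_{j2}|$ and $|\beta_{j5}|$ near $\vec n_*$. Call $\vec e^*\in\R^6$ \emph{Alfv\'en dominated} if
\begin{equation}\label{dom}
e^*_1=e^*_3=e^*_4=e^*_6=\eta>0,\qquad e^*_2,\,e^*_5\ge(1+8\bar\beta)\eta .
\end{equation}

\begin{theorem}\label{nash}
Let $\vec e^*$ be Alfv\'en dominated. There are $\delta_0,C>0$ with the following property. Let $\psi_0$ and $0<\delta\le\delta_0$ be smooth on an open set $\Omega$, with
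\begin{equation}\label{hyp}
\nabla\psi_0\in\cM,\qquad |\nabla\psi_0-Z_*|\le\delta_0,\qquad |\vec e(\nabla\psi_0)-\delta^2\vec e^*|\le\tfrac12\eta\delta^2 .
\end{equation}
Then, for every continuous $\varsigma:\Omega\to(0,\infty)$, there is $\psi\in C^1(\Omega)$ with
\[
\nabla\psi\in\cK,\qquad |\psi-\psi_0|\le\varsigma,\qquad |\nabla\psi-\nabla\psi_0|\le C\delta .
\]
\end{theorem}

\begin{proof}
Choose $\chi_l\in C_c^\infty(\Omega)$ with $\sum_l\chi_l^2=1$, such that the supports are locally finite and at most two contain any given point. They are obtained by composing such a partition on $\R$ with a smooth proper function on $\Omega$. By \emph{removing} a smooth positive function $y=O(\delta^2)$ from family $j$, we mean applying Lemma \ref{step} successively with $\varrho=\chi_l\sqrt y$, $l=1,2,\dots$. The result is smooth, and at most two of these steps affect any point.

We first describe one stage. For $j=1,3,4,6$ remove
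\[
y_j=e_j(\nabla\psi_0)-\tfrac14\eta\delta^2\in\big[\tfrac14\eta\delta^2,\tfrac54\eta\delta^2\big].
\]
Afterwards these four energies equal $\frac14\eta\delta^2+O(\delta^3)$. Each Alfv\'en energy has changed by at most $5\bar\beta\eta\delta^2+O(\delta^3)$. For $j=2,5$ let $y_j$ be the new value of $e_j$ minus $\frac14\delta^2e_j^*$. By \eqref{dom},
\[
y_j\ge\big(\tfrac34e_j^*-\tfrac12\eta-5\bar\beta\eta-O(\delta)\big)\delta^2\ge\big(\tfrac14\eta-O(\delta)\big)\delta^2>0 .
\]
Remove $y_2$ and $y_5$ as well. The coefficients $\beta$ vanish for these two families, so the resulting map $\psi_1$ satisfies
\[
\nabla\psi_1\in\cM,\qquad \nabla\psi_1=\nabla\psi_0+O(\delta),\qquad \vec e(\nabla\psi_1)=\tfrac14\delta^2\vec e^*+O(\delta^3).
\]
At most twelve steps affect any point. Hence Lemma \ref{step} applies throughout with one constant $C_0$, determined by $\vec e^*$ and $\bar\beta$. For small $\delta_0$, the last inequality of \eqref{hyp} holds for $\psi_1$ with $\delta/2$ in place of $\delta$.

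Iteration gives maps $\psi_q$ with
\[
|\nabla\psi_{q+1}-\nabla\psi_q|\le C_12^{-q}\delta,\qquad |\psi_{q+1}-\psi_q|\le2^{-q-1}\varsigma,\qquad \vec e(\nabla\psi_q)=O(4^{-q}\delta^2).
\]
All gradients stay within $O(\delta_0)$ of $Z_*$, so the constants do not depend on $q$. The limit $\psi$ is $C^1$, with $\nabla\psi\in\cM$ and $\vec e(\nabla\psi)=0$. By Lemma \ref{chart}, $\nabla\psi\in\cK$.
\end{proof}

\section{Riemann Solutions without Slow Shocks}\label{s5}

\subsection{Compression Fans}

Fix a slow family $i\in\{3,4\}$. For $\eta>0$ define $\vec e^*$ by
\[
e_1^*=e_3^*=e_4^*=e_6^*=\eta,\qquad \sum_je_j^*=1,\qquad \sum_j\mu_je_j^*=\mu_i,
\]
with the speeds evaluated at $\vec U_*$. Thus the unresolved energy travels, on average, at the slow speed. As $\eta\to0$,
\[
e_2^*\to\frac{\mu_5-\mu_i}{\mu_5-\mu_2},\qquad e_5^*\to\frac{\mu_i-\mu_2}{\mu_5-\mu_2},\qquad 
\sum_je_j^*\,\vec g_j\cdot\vec r_i\to\frac{(\mu_5-\mu_i)(\mu_i-\mu_2)}{\mu_5-\mu_2}\,T_i .
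\]
All three limits are positive, by $\mu_2<\mu_i<\mu_5$ and Lemma \ref{signs}. Fix $\eta$ so small that $\vec e^*$ is Alfv\'en dominated and the last sum is positive.

\begin{lemma}\label{fan}
For $\vec n_l$ near $\vec n_*$ and small $\ell>0$, there are an interval $[\xi_l,\xi_r]$ of length $\ell$, with $\xi_l=\mu_i(\vec n_l)+O(\ell)$, and smooth functions $Z(\xi)\in\cM$ and $\varepsilon(\xi)$ on it with the following properties.
\begin{enumerate}
\item $Z(s/t)$ is the gradient of a map $\psi_0$ that is homogeneous of degree one.
\item $\varepsilon$ vanishes at both endpoints, $-C\le\varepsilon''\le-1/C$, $|Z'|\le C$, and $|\vec e(Z)-\varepsilon\vec e^*|\le\frac14\eta\varepsilon$.
\item $\vec n(\xi_l)=\vec n_l$. The state $\vec n_r=\vec n(\xi_r)$ is smooth in $(\ell,\vec n_l,S)$ up to $\ell=0$. There $\partial_\ell\vec n_r$ is a nonzero multiple of $\vec r_i$ along which $\mu_i$ decreases.
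\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{chart} and $\mu_2\ne\mu_5$, the functions $\vec n,e_1,e_3,e_4,e_6$ and the last two entries of $\Delta$ form a chart of $\cM$. Let $Z(\vec n,\xi,\varepsilon)$ be the point with coordinates $(\vec n,\eta\varepsilon,\eta\varepsilon,\eta\varepsilon,\eta\varepsilon,\varepsilon,-\xi\varepsilon)$. It lies in $\cK$ when $\varepsilon=0$. Hence
\[
\Delta=\varepsilon\,(\vec R,1,-\xi),\qquad \vec e=\varepsilon\,\hat{\vec e},
\]
with $\vec R$ and $\hat{\vec e}$ smooth in $(\vec n,\xi,\varepsilon)$. At the base point $(\vec n_*,\mu_i(\vec n_*),0)$ we have $\hat{\vec e}=\vec e^*$ and $\vec R=\sum_je_j^*\vec g_j$. So near this point $|\hat{\vec e}-\vec e^*|\le\eta/4$ and $\tau:=\vec R\cdot\vec r_i>0$.

Let $\vec n$ and $\varepsilon$ depend on $\xi=s/t$. The map $\psi_0=s(\vec n,\hat E)+t(J\vec z,Q)$ has gradient $Z$ if $J\vec z'+\xi\vec n'=0$ and $Q'+\xi\hat E'=0$. Given the first equation, $Q'+\xi\hat E'=-\varepsilon(1+\xi\vec R\cdot\vec n')$. It therefore suffices to solve
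\begin{equation}\label{ode}
(\Phi''(\vec n)+\xi J)\vec n'+(\varepsilon\vec R)'=0,\qquad 1+\xi\,\vec R\cdot\vec n'=0 .
\end{equation}
At the base point, the matrix multiplying $(\vec n',\varepsilon')$ is
\[
\begin{pmatrix}\Phi''+\mu_iJ&\vec R\\ \mu_i\vec R^\top&0\end{pmatrix}.
\]
It is invertible, because its symmetric block has kernel $\R\vec r_i$ and $\tau\ne0$. Thus \eqref{ode} is a regular system of ordinary differential equations near the base point.

At any point with $\varepsilon=0$, multiplying the first equation by $\vec r_i$ gives
\begin{equation}\label{edge}
(\xi-\mu_i)\,\vec r_i\cdot J\vec n'+\tau\varepsilon'=0 .
\end{equation}
If also $\xi=\mu_i(\vec n)$, then $\varepsilon'=0$ and $\vec n'=-\vec r_i/(\mu_i\tau)$. At such a point, differentiate the first equation of \eqref{ode}, multiply by $\vec r_i$, and use \eqref{eig}. This gives
\[
\varepsilon''=-\frac{\vec g_i\cdot\vec r_i+\tau}{\mu_i^2\tau^3}<0 .
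\]
By continuity, $-C\le\varepsilon''\le-1/C$ on all trajectories near the base point.

Solve \eqref{ode} with $\vec n(\xi_l)=\vec n_l$ and $\varepsilon(\xi_l)=0$. The quotient $\varepsilon(\xi_l+\ell)/\ell$ is smooth in $(\xi_l,\ell,\vec n_l)$, and it equals $\varepsilon'(\xi_l)$ at $\ell=0$. By \eqref{edge}, this value vanishes at $\xi_l=\mu_i(\vec n_l)$, where its derivative in $\xi_l$ is $-(\mu_i\tau)^{-2}$. The implicit function theorem gives a smooth $\xi_l(\ell,\vec n_l)$ with $\varepsilon(\xi_l+\ell)=0$. At $\ell=0$ we have $\partial_\ell\vec n_r=-\vec r_i/(\mu_i\tau)$. The derivative of $\mu_i$ in this direction is $-\vec g_i\cdot\vec r_i/\tau<0$.
\end{proof}

\begin{theorem}\label{wave}
Let $\vec U_l$ and $\vec U_r$ be the end states in Lemma \ref{fan}. Their Riemann problem has a sequence of isentropic solutions that are continuous on $\{t\ge0\}$ except at the origin and stay within $O(\ell)$ of $\vec U_l$. They equal $\vec U_l$ and $\vec U_r$ on the two sides of a fixed sector, whose edges move at the slow speed of $\vec U_l$ up to $O(\ell)$. No subsequence converges in $L^1_{loc}$. In particular, infinitely many of these solutions are distinct.
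\end{theorem}

\begin{proof}
Let $\Omega=\{t>0,\ \xi_l<s/t<\xi_r\}$. Extend $\psi_0$ linearly to both sides of $\Omega$, where its gradient lies in $\cK$. Apply Theorem \ref{nash} with
\[
\delta=\sqrt{\varepsilon(s/t)}=O(\ell),\qquad \varsigma=q^{-1}\min\{1,\operatorname{dist}(\cdot,\partial\Omega)\},\qquad q=1,2,\dots
\]
Extend the resulting map $\psi^{(q)}$ by $\psi_0$. It is Lipschitz, and its gradient lies in $\cK$. The gradient is continuous away from the origin, because $\delta$ tends to zero at the edges. Lemma \ref{mass} gives the solutions. The edges of $\Omega$ become rays, since $X_1$ is linear on them.

Suppose that a subsequence converged in $L^1_{loc}$. Its limit would be an isentropic solution. By \eqref{pot}, its potential would be $\lim\psi^{(q)}=\psi_0$. This is impossible, since $\nabla\psi_0\notin\cK$ in $\Omega$.
\end{proof}

\subsection{General Riemann Data}

We use Lax's construction \cite{La}, \cite[Chapters 8 and 9]{Da}, which applies near $\vec U_*$ by Lemmas \ref{speeds} and \ref{signs}. Each of the seven families has a wave curve $\mathcal W(y,\vec U)$ that is $C^1$ in $(y,\vec U)$ and tangent to the eigenvector at $y=0$. For a genuinely nonlinear family, $y>0$ gives a rarefaction. The branch $y<0$, along which the characteristic speed decreases, gives a Lax shock that dissipates $\mathcal E$. The composition of the seven curves, started at $\vec U_L$, is a local diffeomorphism of the parameters. Its inverse at $\vec U_R$ determines the \emph{Lax solution}.

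\begin{theorem}\label{main}
Let $\vec U_*$ be generic, and let $\vec U_L,\vec U_R$ be sufficiently close to $\vec U_*$. Suppose that their Lax solution contains a slow shock. Then the Riemann problem has infinitely many entropy solutions on $\{t\ge0\}$ with the following properties.
\begin{enumerate}
\item $\|\vec U-\vec U_L\|_{L^\infty}\le C|\vec U_R-\vec U_L|$.
\item $\vec U$ is continuous for $t>0$ outside at most five rays. Across each ray it jumps between constant states, by a fast Lax shock, an Alfv\'en discontinuity or a contact discontinuity.
\item $\vec U$ has strong one-sided traces on every Lipschitz curve $x=x(t)$.
\end{enumerate}
The set of these solutions is not precompact in $L^1_{loc}$.
\end{theorem}

\begin{proof}
For both slow families, replace the branch $y<0$ by the curve $\ell\mapsto\vec U_r$ of Lemma \ref{fan}. Along an eigenvector, the corresponding speeds satisfy $d\mu=D\,d\lambda$. So the new branch leaves $\vec U_l$ in the same direction as the shock branch. Take $y$ to be a negative multiple of $\ell$, with a factor depending smoothly on $\vec U_l$, so that the tangents agree. The modified curves are then $C^1$ in $(y,\vec U_l)$.

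By the inverse function theorem, the modified curves connect $\vec U_L$ to $\vec U_R$ with parameters of size $O(|\vec U_R-\vec U_L|)$. At least one slow parameter is negative. Otherwise these parameters would also describe the Lax solution, which would then have no slow shock.

Use the solutions of Theorem \ref{wave} for the negative slow parameters, and classical waves for all the others. By strict hyperbolicity the waves occupy disjoint sectors, so they fit together into weak solutions. Inequality \eqref{second} is an equality except at the fast shocks. There the mass flux is continuous and $S$ increases along particle paths, so \eqref{second} holds. Properties 1 and 2 and the last assertion follow from Theorem \ref{wave}. Finally, for each $t>0$ the bounded function $\vec U(t,\cdot)$ has one-sided limits everywhere. Property 3, in the sense of \cite{LV}, follows by dominated convergence.
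\end{proof}

\begin{corollary}\label{lip}
There are Lipschitz initial data, arbitrarily close to $\vec U_*$ in $L^\infty$ and of arbitrarily small total variation, that have infinitely many global entropy solutions with strong traces. Apart from one space-time point, all discontinuities of these solutions are classical admissible jumps.
\end{corollary}

\begin{proof}
Take $\vec U_L$ and $\vec U_R$ near $\vec U_*$ on one integral curve of a slow family, with the larger speed at $\vec U_L$. Their Lax solution contains a slow shock, since the wave curve is tangent to the integral curve. On $0\le t<1$, join them by the simple compression wave centered at $(t,x)=(1,0)$. Its initial data are Lipschitz. Continue from $t=1$ by Theorem \ref{main}.
\end{proof}

\begin{remark}
These solutions are also planar solutions of the multidimensional equations, with $\nabla\cdot\vec B=0$ exactly. Hence they solve the symmetrizable system of \cite{WS}. A convergence proof for an RMHD scheme therefore cannot identify the limit using only conservation, the divergence constraint, \eqref{second}, smallness in $L^\infty$, strong traces and admissibility of jumps. We do not claim that any particular scheme converges to these solutions.
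\end{remark}

\section{Shock-Free Solutions for Piecewise Smooth Data}\label{s6}

The fully continuous solutions of Theorem \ref{wave} do not require constant states or a special relation between the two sides of the jump.

\begin{theorem}\label{smooth}
Let $\vec U_*$ be generic, and let $\Sigma$ be its isentrope. Every neighborhood of $(\vec U_*,\vec U_*)$ in $\Sigma\times\Sigma$ contains a nonempty open set $\mathcal O$ with the following properties. The Lax solution of each pair in $\mathcal O$ contains a slow shock. Let $\vec U_0:\R\to\Sigma$ be smooth up to $x=0$ on each side and constant for large positive and large negative $x$, with $(\vec U_0(0-),\vec U_0(0+))\in\mathcal O$. Then, for some $T>0$, there are infinitely many isentropic solutions on $[0,T)\times\R$ with data $\vec U_0$ that are continuous except at the origin. For Riemann data one can take $T=\infty$.
\end{theorem}

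\begin{proof}
Fix a fan $\psi_0$ from Lemma \ref{fan} with $\vec n_l=\vec n_*$ and $\ell$ small. Let $\mathcal O$ be the $\nu$-neighborhood of its pair of end states, with $\nu>0$ to be chosen. The first assertion holds for small $\ell$ and $\nu$, by part 3 of that lemma.

Extend each half of $\vec U_0$ to smooth isentropic data on $\R$. The system is symmetrizable, so these data have local smooth solutions \cite[Chapter 5]{Da}, which are isentropic. Let $\psi^l,\psi^r$ be their potentials, and let $\psi_0^l,\psi_0^r$ be the linear extensions of $\psi_0$ from the two edges. Take $T\le\nu$ small and put $\Omega=\{0<t<T,\ \xi_l<\xi<\xi_r\}$, where $\xi=s/t$. In this proof $O(\nu)$ includes the finitely many derivatives $(t\partial_t)^m\partial_\xi^{m'}$ that are needed. By Taylor's formula, $\psi^{l}-\psi_0^{l}$ and $\psi^{r}-\psi_0^{r}$ are $t\,O(\nu)$ on $\Omega$ for small $T$. For Riemann data this holds with $T=\infty$.

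Let $\chi(\xi)$ equal one near $\xi_l$ and zero near $\xi_r$, and set
\[
\psi_\sharp=\psi_0+\chi(\psi^l-\psi_0^l)+(1-\chi)(\psi^r-\psi_0^r).
\]
This map agrees to first order with $\psi^l$ and $\psi^r$ on the respective edges. Hence each residual $y(t,\xi)=\cN_m(\nabla\psi_\sharp)$, $m=1,2$, is $O(\nu)$ and vanishes on the edges.

We remove the two residuals separately. Put $\bar y(t)=\int_{\xi_l}^{\xi_r}y\,d\xi$, choose $\chi_0\in C_c^\infty(\xi_l,\xi_r)$ with integral one, and define
\[
\omega=\Big(\int_0^tt'\bar y(t')\,dt'\Big)\chi_0(\xi)\,d\xi-t\Big(\int_{\xi_l}^{\xi}(y-\bar y\chi_0)\,d\xi'\Big)dt .
\]
Then $d\omega=ty\,dt\wedge d\xi=y\,dt\wedge ds$. The coefficients of $\omega$ in the basis $dt,ds$ are $t\,O(\nu)$ and vanish to second order on both edges. In the corresponding pair \eqref{pairs}, replace $\vec C$ by $\vec C+\vec C'$, where $\vec C'\cdot d\vec A=\omega$. This changes $\cN_m\,dt\wedge ds$ by $-d\omega$.

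The resulting map $\psi_\flat$ satisfies $\nabla\psi_\flat\in\cM$ and $\nabla\psi_\flat-\nabla\psi_0=O(\nu)$. It still matches $\psi^l$ and $\psi^r$ to first order. Thus $\vec e(\nabla\psi_\flat)-\vec e(\nabla\psi_0)$ vanishes on the edges and has $\xi$-derivative $O(\nu)$. Since $\varepsilon\ge(\xi-\xi_l)(\xi_r-\xi)/(2C)$, this difference is at most $\eta\varepsilon/4$ when $\nu$ is small. Therefore $\psi_\flat$ satisfies \eqref{hyp} with $\delta=\sqrt\varepsilon$. We conclude as in the proof of Theorem \ref{wave}, using $\psi^l$ and $\psi^r$ outside $\Omega$.
\end{proof}

\section{Conclusions}\label{s7}

We proved that, near every generic state of the one-dimensional RMHD equations, a weak slow shock can be replaced in infinitely many ways by a continuous isentropic wave, together with classical waves of the other families. The energy that the shock would turn into heat is instead stored in Alfv\'en oscillations. These can travel with the compression because the slow speed lies between the two Alfv\'en speeds. The mechanism is unavailable for fast shocks, in agreement with the uniqueness theory for extremal shocks \cite{LV}. Consequently the second law, strong traces and Lax's conditions together do not determine the solution of a small Riemann problem.

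The proof does not cover strong shocks, $C^\infty$ initial data or coplanar states. It also does not cover non-relativistic MHD, where the speeds come in opposite pairs and Lemma \ref{indep} fails.

\end{document}
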